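# The Schur indices of finite quasisimple groups are at most two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture that every irreducible character of a finite quasisimple group has rational Schur index 1 or 2. We prove the same bound for every finite reductive group, with no restriction on the centre, the characteristic or the size of the field.

## 1. Introduction

Write $m(\chi)$ for the Schur index over $\mathbb Q$ of an irreducible character $\chi$ of a finite group. A conjecture arising from work of Feit, Gow, Ohmori and Turull asserts that $m(\chi)\le 2$ for quasisimple groups; see [Tu3], [Ge2, §1] and [TV, §2.1]. For perfect groups, every positive integer occurs as a Schur index [Tu3].

The best previous results that I know of treat particular families:

- the sporadic groups and their covers (Feit [Fe]);
- the double covers of alternating groups, and $SL_n(q)$ (Turull [Tu1, Tu2]);
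- several families of classical groups, and the types ${}^2B_2$, ${}^2G_2$, $G_2$, ${}^3D_4$ (Gow, Ohmori, Barry, Enomoto; see [Go1, Go2, Oh2] and [TV, §3]);
- unipotent characters (Lusztig, Ohmori, Geck; see [Lu3, Ge1, Ge2]);
- the groups $F_4(q)$ (Trefethen and Vinroot [TV]).

Ohmori [Oh1] announced upper bounds for exceptional groups, based on generalized Gelfand–Graev characters. Real characters have index at most 2 by the Brauer–Speiser theorem, and [TV] lists the non-real characters of $E_7(q)_{\rm ad}$ and $E_8(q)$.

We settle the conjecture.

**Theorem A.** *If $X$ is a finite quasisimple group, then $m(\chi)\le2$ for all $\chi\in\operatorname{Irr}X$.*

**Theorem B.** *If $\mathbf G$ is a connected reductive group with a Steinberg endomorphism $F$, then $m(\chi)\le2$ for all $\chi\in\operatorname{Irr}\mathbf G^F$.*

Thus every simple component of the rational group algebra is a matrix algebra over a field or over a quaternion algebra. The bound is attained by $SL_2(5)$. The induction is driven by a result on arbitrary finite groups.

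**Theorem C.** *Let $X$ be a finite group, $r$ a prime and $n$ a power of $r$. Suppose that the $r$-part of $m(\varphi)$ divides $n$ whenever $z\in X$ has order $r$ and $\varphi\in\operatorname{Irr}C_X(z)$. Then the $r$-part of $m(\chi)$ divides $n$ for all $\chi\in\operatorname{Irr}X$.*

The method comes from Ladisch [La], who extends the Brauer–Witt theorem to Clifford theory. He treats rationality data as elements of an abelian group, in which complex conjugation gives inverses and fibre products give products. He then works one prime at a time and descends to elementary subgroups. We use the same scheme to bound the order of a Brauer class. The additional step is to show that each elementary subgroup that contributes can be handled directly or lies in a smaller reductive group.

The classical types follow quickly from the Chevalley involution, whose action on characters was studied by Prasad [Pr] and Arote–Mishra [AM]. The main work concerns $E_7$, $E_8$ and ${}^2F_4$. Theorem A also uses the classification of finite simple groups, Feit's results on sporadic groups, and subgroup data from the ATLAS.

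## 2. Brauer classes

Characters take values in $\overline{\mathbb Q}$. A field $K$ is a number field or a finite extension of $\mathbb Q_\ell$. In the latter case an arbitrary embedding $\overline{\mathbb Q}\to\overline{\mathbb Q}_\ell$ is fixed.

If $\chi\in\operatorname{Irr}X$ is $K$-valued, let $[\chi]_K\in\operatorname{Br}(K)$ be the class of its simple component of $KX$. For any $\chi$, the Schur index $m_K(\chi)$ is the order of $[\chi]_{K(\chi)}$, and it divides $m(\chi)$. Put $m_\ell=m_{\mathbb Q_\ell}$. Let $R_K(X)$ be the ring of virtual characters of $KX$-modules.

Call $\chi$ **small** if $m(\chi)\le2$. Call $X$ small if all its irreducible characters are small. We use the following standard facts [Ya, Fe, BS].

**(S1)** A $K$-valued virtual character $\Xi$ lies in $R_K(X)$ if and only if $m_K(\varphi)$ divides $\langle\Xi,\varphi\rangle$ for all $\varphi\in\operatorname{Irr}X$.

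**(S2)** For $K$-valued irreducible characters, $[\chi\boxtimes\chi']_K=[\chi]_K+[\chi']_K$. If $\varphi$ is a $K$-valued constituent of multiplicity one of a restriction of $\chi$, then $[\chi]_K=[\varphi]_K$.

**(S3)** For a finite extension $K'/K$, the index $m_K(\chi)$ divides $[K':K]\,m_{K'}(\chi)$.

**(S4)** The index $m(\chi)$ is the least common multiple of the local indices. The real and 2-adic indices are at most 2. For odd $\ell$ we have $m_\ell(\chi)\mid\ell-1$. If $\ell\nmid|X|$, then $m_\ell(\chi)=1$.

**(S5)** (Benard–Schacher.) Let $m=m(\chi)$. Then $\mathbb Q(\chi)$ contains a primitive $m$th root of unity $\zeta_m$. If $\sigma(\zeta_m)=\zeta_m^b$, the Hasse invariants of $[\chi]$ at primes $\mathfrak p$ and $\sigma\mathfrak p$ differ by the factor $b$.

**Lemma 2.1.** *Suppose that $\chi^\sigma=\chi\circ\alpha$ for a Galois automorphism $\sigma$ and some $\alpha\in\operatorname{Aut}X$. Then $\sigma$ fixes $\zeta_{m(\chi)}$. In particular, if $\bar\chi=\chi\circ\alpha$, then $\chi$ is small.*

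*Proof.* The map $\alpha$ induces an automorphism of the simple component of $\mathbb QX$ belonging to $\chi$, acting as $\sigma^{\pm1}$ on its centre. So the invariants at $\mathfrak p$ and $\sigma\mathfrak p$ agree. By (S5), $(b-1)[\chi]=0$. ∎

The next lemma is an index-two case of the multiplicativity under fibre products used in [La, §4]. We prove it directly.

**Lemma 2.2.** *For $i=1,2$, let $N_i$ have index 2 in $X_i$ and let $\psi_i\in\operatorname{Irr}N_i$ be small. If $\psi_i$ is not $X_i$-invariant, assume also that $\chi_i=\operatorname{Ind}_{N_i}^{X_i}\psi_i$ is small. Then every irreducible character $\chi$ of $X=X_1\times_{C_2}X_2$ over $\psi=\psi_1\boxtimes\psi_2$ is small.*

*Proof.* Let $K=\mathbb Q(\chi)$. Galois automorphisms over $K$ map each $\psi_i$ to an $X_i$-conjugate. So $\psi_i$ is $K$-valued if it is invariant, and $\chi_i$ is $K$-valued otherwise.

If both $\psi_i$ are invariant, then $\chi$ extends $\psi$. If neither is, then $\chi$ occurs once in $(\chi_1\boxtimes\chi_2)|_X$. In both cases (S2) applies.

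By symmetry, assume now that only $\psi_1$ is invariant. Let $\rho_1$ be a matrix representation of $X_1$ whose character extends $\psi_1$, and let $\rho_2$ afford $\chi_2$. Then $\rho=(\rho_1\otimes\rho_2)|_X$ affords $\chi$. Let $\nu_i$ be the sign character of $X_i/N_i$, so that $\nu_1=\nu_2$ on $X$.

Choose a large finite Galois extension of $K$, with group $\Gamma$. Over it there are matrices $P_\sigma,Q_\sigma,S$, and there is a homomorphism $j:\Gamma\to\mathbb Z/2$, such that
$$P_\sigma\,\sigma(\rho_1)P_\sigma^{-1}=\nu_1^{j(\sigma)}\rho_1,\qquad Q_\sigma\,\sigma(\rho_2)Q_\sigma^{-1}=\rho_2,\qquad S\rho_2S^{-1}=\nu_2\rho_2,\qquad S^2=1.$$
The matrices $R_\sigma=P_\sigma\otimes S^{j(\sigma)}Q_\sigma$ conjugate $\sigma(\rho)$ to $\rho$. The scalar cocycle $P_\sigma\sigma(P_\tau)P_{\sigma\tau}^{-1}$ represents $[\psi_1]_K$. Likewise the cocycles of $Q$ and $R$ represent $[\chi_2]_K$ and $[\chi]_K$.

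By Schur's lemma, $Q_\sigma\sigma(S)Q_\sigma^{-1}=\pm S$. So the third cocycle is, up to signs, the product of the first two. Hence $2[\chi]_K=2[\psi_1]_K+2[\chi_2]_K=0$. ∎

## 3. Descent to elementary subgroups

Fix a prime $r$. A subscript $(r)$ denotes localisation at $r$. For each cyclic $r'$-subgroup $C\le X$, choose a Sylow $r$-subgroup $R$ of $N_X(C)$ and put $E_C=C\rtimes R$. Let $e_C$ be the characteristic function of
$$\{g\in E_C:\ g_{r'}\text{ generates }C\}.$$
The following form of the Brauer–Witt reduction keeps track of supports; compare [La, §7]. The functions $e_C$ are instances of Dress's idempotents [Dr].

**Proposition 3.1.** *We have $e_C\in R_{\mathbb Q}(E_C)_{(r)}$. If a virtual character $\Xi$ of $X$ satisfies $e_C\Xi|_{E_C}\in R_K(E_C)_{(r)}$ for all $C$, then $\Xi\in R_K(X)_{(r)}$.*

*Proof.* For a prime $t$ dividing $|C|$, the group $E_C$ acts affinely on $C/C^t\cong\mathbb F_t$. Let $\pi_t$ be the permutation character. Then $\pi_t(g)=0$ if $g_{r'}\notin C^t$, and $\pi_t(g)\in\{1,t\}$ otherwise. Therefore
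$$e_C=\prod_t t^{-1}(\pi_t-1)(\pi_t-t).$$

Put $u=\sum_C\operatorname{Ind}_{E_C}^Xe_C$, with $C$ running over representatives of the conjugacy classes. If $g_{r'}$ generates $C$, then $u(g)$ is the number of fixed points of $g_r$ on $N_X(C)/E_C$. This number is prime to $r$. So $u$ satisfies an integer polynomial whose constant term is prime to $r$, and $u$ is a unit of $R_{\mathbb Q}(X)_{(r)}$. Finally,
$$u\,\Xi=\sum_C\operatorname{Ind}_{E_C}^X(e_C\Xi|_{E_C}).\qquad∎$$

**Proof of Theorem C.** Let $K=\mathbb Q(\chi)$. By (S1) and Proposition 3.1, it suffices to show that $ne_C\chi|_E\in R_K(E)_{(r)}$ for each $E=E_C=C\rtimes R$.

Suppose that $C_R(C)\ne1$. This normal subgroup of $R$ contains an element $z\in Z(R)$ of order $r$, and $E\le C_X(z)$. By hypothesis and (S1), $n\chi|_{C_X(z)}\in R_K(C_X(z))_{(r)}$. Restrict to $E$ and multiply by $e_C$.

Now suppose that $R$ acts faithfully on $C=\langle c\rangle$. Let $\zeta$ be a root of unity of order $|C|$. Regard both $R$ and $\Gamma=\operatorname{Gal}(K(\zeta)/K)$ as subgroups of
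$$(\mathbb Z/|C|)^\times=\operatorname{Gal}(\mathbb Q(\zeta)/\mathbb Q).$$
Then $\chi(c)\in\mathbb Z[\zeta]^{\Gamma R}$.

For each integer $a$, make $K(\zeta)$ into a $K$-representation of $C\rtimes(R\cap\Gamma)$. Here $c$ acts by multiplication by $\zeta^a$, and $R\cap\Gamma$ acts by field automorphisms. The induced representation of $E$ has trace $\sum_{\sigma\in\Gamma R}\sigma(\zeta^a)$ at $c$.

Since $r$ is unramified in $\mathbb Q(\zeta)$, the trace map $\mathbb Z_{(r)}[\zeta]\to\mathbb Z_{(r)}[\zeta]^{\Gamma R}$ is surjective. So some $\Theta\in R_K(E)_{(r)}$ has $\Theta(c)=\chi(c)$. By Galois conjugation, $\Theta$ and $\chi$ agree on all generators of $C$. These generators form the support of $e_C$, because $R$ acts faithfully. Thus $e_C\chi|_E=e_C\Theta\in R_K(E)_{(r)}$. ∎

**Lemma 3.2.** *Let $\ell$ be an odd prime and $E=P\rtimes Y$, where $P\ne1$ is a cyclic $\ell$-group and $Y$ is an $\ell'$-group. Put $Y_0=C_Y(P)$ and let $\varphi\in\operatorname{Irr}E$.*

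*(a) If $t\in Z(Y)$ and $t^{\ell-1}=1$, then $m_\ell(\varphi)$ divides $|Y:Y_0\langle t\rangle|$.*

*(b) If $k$ is 4 or an odd prime and $k\mid m_\ell(\varphi)$, then $Y_0$ has an element of order $k$.*

*Proof.* If $P\le\ker\varphi$, then $m_\ell(\varphi)=1$. Otherwise $\varphi$ is induced from an irreducible character $\theta\boxtimes\eta$ of $P\times Y_0$. Indeed, $Y/Y_0$ is cyclic of order dividing $\ell-1$ and acts freely on the nontrivial characters of $P$. Part (b) now follows from (S4) and (S5).

The restriction $\varphi|_Y=\operatorname{Ind}_{Y_0}^Y\eta$ is multiplicity-free. If $\psi$ is one constituent, the others have the form $\psi\mu$ with $\mu\in\operatorname{Irr}(Y/Y_0)$. Put $K=\mathbb Q_\ell(\varphi)$. Since $m_\ell(\psi)=1$, facts (S2) and (S3) show that $m_\ell(\varphi)$ divides $[K(\psi):K]$.

Each $\sigma\in\operatorname{Gal}(K(\psi)/K)$ maps $\psi$ to some $\psi\mu_\sigma$. The values of all $\mu$, and the scalar $\psi(t)/\psi(1)$, lie in $\mathbb Q_\ell$. Hence $\mu_\sigma(t)=1$, and $\sigma\mapsto\mu_\sigma$ embeds the Galois group in a quotient of $\operatorname{Irr}(Y/Y_0\langle t\rangle)$. This proves (a). ∎

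## 4. Facts about reductive groups

Let $\mathbf G$ be connected reductive in characteristic $p$, with Steinberg endomorphism $F$ and dual group $\mathbf G^*$. A *component* is a simple factor of $[\mathbf G,\mathbf G]$, together with the least power of $F$ that stabilises it. A component is *exceptional* if it has type $G_2$, $F_4$, $E_6$, $E_7$ or $E_8$, twisted or not, or type ${}^2B_2$.

Call $\chi\in\operatorname{Irr}\mathbf G^F$ **rigid** if no other irreducible character has the same scalar products with all Deligne–Lusztig characters $R_{\mathbf T}^{\mathbf G}(\theta)$. We quote the following results; [GM] is a general reference.

**(L1)** Jordan decomposition [Lu1, 4.23], [Lu2, 5.1]. Each $\chi$ in the Lusztig series $\mathcal E(\mathbf G^F,s)$ has an associated $C_{\mathbf G^*}(s)^F$-orbit $\mathcal O$ of unipotent characters of $C^\circ_{\mathbf G^*}(s)^F$. If $(\mathbf T,\theta)$ is dual to $(\mathbf T^*,s)$, then
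$$\langle R_{\mathbf T}^{\mathbf G}(\theta),\chi\rangle=\pm\sum_{\lambda\in\mathcal O}\langle R_{\mathbf T^*}^{C^\circ(s)}(1),\lambda\rangle,$$
with a sign that depends only on $s$. The character $\theta$ has the same order as $s$. If $Z(\mathbf G)$ is connected, then so is $C_{\mathbf G^*}(s)$, and $\chi\mapsto\lambda$ is a bijection. In that case $\chi$ is rigid exactly when $\lambda$ is. A Galois automorphism that raises $|\mathbf G^F|$th roots of unity to the power $k$ maps the series of $s$ to that of $s^k$.

**(L2)** [DM2, 13.22, 13.25, 13.30]. Suppose that $Z(\mathbf G)$ is connected and $C_{\mathbf G^*}(s)$ is a Levi subgroup, dual to $\mathbf L$. Then $s$ defines a linear character $\hat s$ of $\mathbf L^F$, and $\lambda\mapsto\pm R_{\mathbf L}^{\mathbf G}(\hat s\lambda)$ is a Jordan decomposition. Lusztig induction commutes with Galois automorphisms and with restriction along regular embeddings.

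**(L3)** If $\ell\ne p$, then $R_{\mathbf T}^{\mathbf G}(\theta)\in R_{\mathbb Q_\ell(\theta)}(\mathbf G^F)$. This follows from its construction by $\ell$-adic cohomology.

**(L4)** The character formula [DM2, 12.2] has two consequences. If $R_{\mathbf L}^{\mathbf G}(f)(g)\ne0$, then the semisimple part $g_{\rm ss}$ is $\mathbf G^F$-conjugate to $h_{\rm ss}$ for some $h\in\mathbf L^F$ with $f(h)\ne0$. If $C^\circ_{\mathbf G}(g_{\rm ss})\le\mathbf L$, then ${}^*R_{\mathbf L}^{\mathbf G}(f)(g)=f(g)$.

**(L5)** [DM1, §6], [Ca, §§13.8–13.9]. If there is no exceptional component, all unipotent characters are rigid, and hence rational-valued. In types $E_6$, ${}^2E_6$ and ${}^2B_2$ exactly two unipotent characters are not rigid. They form a complex conjugate cuspidal pair, with field $\mathbb Q(\zeta_3)$ in the first two types. In type $E_7$ the non-rigid ones are $E_7[\pm\xi]$, $\phi_{512,11}$, $\phi_{512,12}$, and the four characters in the Harish-Chandra series of the cuspidal pair of $E_6$.

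In types $E_6$, ${}^2E_6$ and $E_7$, each non-rigid unipotent character has multiplicity $\pm1$ in some $R_{\mathbf T}(1)$. For the cuspidal characters, take the Coxeter torus. For the two $\phi_{512}$, take a Weyl group element of order 9. For the other four, take the Coxeter torus of the Levi subgroup $E_6$.

**(L6)** [Ge2, §1], summarising work of Gow, Lusztig, Ohmori and Geck. For simple $\mathbf G$, all unipotent characters are small, except possibly $E_8[\pm i]$ when $p=5$. These two characters have field $\mathbb Q(i)$. The cuspidal unipotent characters of $E_6(q)$ have Schur index 1. Unipotent characters are obtained from those of the adjoint group by pullback, with unchanged fields and Schur indices [Ge2, §2].

**Lemma 4.1** (compare [Pr, AM]). *Suppose that $F$ is a Frobenius map, or that $\mathbf G$ is simple of Suzuki or Ree type. There is an automorphism $\iota$ of $\mathbf G$, commuting with $F$, that inverts $Z(\mathbf G)$ and $\mathbf G/[\mathbf G,\mathbf G]$ and satisfies $\chi\circ\iota=\bar\chi$ for every rigid $\chi$.*

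*Proof.* Let $\iota$ be the automorphism that preserves an $F$-stable pinning and induces $-w_0$ on the root datum. In the Suzuki and Ree cases $w_0=-1$, and we take $\iota=1$. It inverts the centre and the abelianisation.

On any $F$-stable maximal torus $\mathbf T$ we have $\iota(t)=ht^{-1}h^{-1}$ for some $h\in\mathbf G$. As $\iota$ commutes with $F$, we get $h^{-1}F(h)\in C_{\mathbf G}(\mathbf T)=\mathbf T$. By Lang's theorem we may take $h\in\mathbf G^F$. Hence
$$R_{\mathbf T}^{\mathbf G}(\theta)\circ\iota=R_{\mathbf T}^{\mathbf G}(\theta^{-1})=\overline{R_{\mathbf T}^{\mathbf G}(\theta)}.$$
So $\chi$ and $\overline{\chi\circ\iota}$ have the same scalar products with all $R_{\mathbf T}^{\mathbf G}(\theta)$. ∎

## 5. The inductive step for simple groups

In this section $\mathbf G$ is simple and simply connected. Put
$$G=\mathbf G^F,\qquad \widehat G=\{g\in\mathbf G:\ g^{-1}F(g)\in Z(\mathbf G)\}.$$
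Then $\widehat G/G\cong Z(\mathbf G)$. Fix a regular embedding $\mathbf G\le\widetilde{\mathbf G}$, taking $\widetilde{\mathbf G}=\mathbf G$ in type $E_8$ and in the Suzuki and Ree cases. By Lang's theorem, $\widehat G\,Z(\widetilde{\mathbf G})=\widetilde{\mathbf G}^FZ(\widetilde{\mathbf G})$.

Call $\psi\in\operatorname{Irr}G$ **critical** if it lies under a non-rigid character of $\widetilde{\mathbf G}^F$.

Let $\psi\in\mathcal E(G,s)$ be critical and not unipotent. By (L1) and (L5), the proper subgroup $C^\circ_{\mathbf G^*}(s)$ has an exceptional component. The possibilities are as follows; see [Sh] for the last line.

| $G$ | type of $C^\circ_{\mathbf G^*}(s)$ |
|---|---|
| $E_7$ | $E_6$ |
| $E_8$ | $E_6$, $E_6A_1$, $E_7$, $E_6A_2$, $E_7A_1$ |
| ${}^2F_4$ | $B_2$ |

All of these are Levi subgroups, except $E_6A_2$ and $E_7A_1$, where $s$ has order 3 and 2 respectively. We will use this observation several times:

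$(*)$ In a simple adjoint group, the centre of a Levi subgroup of corank one is a one-dimensional torus. So the normaliser of that Levi subgroup acts on its centre by $z\mapsto z^{\pm1}$.

**Proposition 5.1.** *Assume that $\mathbf H^F$ is small for every proper $F$-stable connected reductive subgroup $\mathbf H<\mathbf G$. Then every critical $\psi\in\operatorname{Irr}G$ is small. If $\mathbf G$ has type $E_7$ and $\psi$ is critical and not $\widehat G$-invariant, then $\operatorname{Ind}_G^{\widehat G}\psi$ is small too.*

*Proof.* Centralisers of semisimple elements of $\mathbf G$ are connected reductive. So Theorem C gives:

$(**)$ If $r\ne p$ and $r\nmid|Z(\mathbf G)|$, then the $r$-part of $m(\psi)$ divides 2.

**Step 1: unipotent characters.** By (L6), only $E_8[\pm i]$ with $p=5$ needs an argument. Here $5\nmid m(\psi)$ by (S5), and $(**)$ deals with the other primes. From now on $\psi$ is not unipotent.

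**Step 2: type $E_7$.** Put $\mathbf L^*=C^\circ_{\mathbf G^*}(s)$, with dual $\mathbf L$. The group $N_{\mathbf G^*}(\mathbf L^*)/\mathbf L^*$ has order 2 and inverts $Z(\mathbf L^*)$. So $C_{\mathbf G^*}(s)$ is connected unless $s^2=1$.

Apply (L2) to $\widetilde{\mathbf G}$ and restrict. Restriction to $G$ is multiplicity-free, so the sum of the $\widehat G$-orbit of $\psi$ is
$$\Psi=\pm R_{\mathbf L}^{\mathbf G}(\hat s\lambda).$$
Here $\lambda$ is one of the two non-real unipotent characters of $\mathbf L^F$.

Let $\ell\ne p$ and $K=\mathbb Q_\ell(\psi)$. By (L1) and (L5), some $R_{\mathbf T}^{\mathbf G}(\theta)$ contains $\psi$ with multiplicity $\pm1$, or possibly $\pm2$ if $s^2=1$. By (L1) and $(*)$ we have $[K(\theta):K]\le2$, and $K(\theta)=K$ if $s^2=1$. So (L3), (S1) and (S3) give $m_\ell(\psi)\le2$.

It remains to bound $m_p(\psi)$. By (S4) and $(**)$, we need only show that $4\nmid m_p(\psi)$ when $p\equiv1\pmod4$. The Frobenius map acts on $Z(\mathbf L^*)$ by $z\mapsto z^{\varepsilon q}$, where $\varepsilon=\pm1$ and $q$ is a power of $p$.

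Suppose that $\varepsilon=1$. Then $\Psi$ is Harish-Chandra induced from the cuspidal character $\hat s\lambda$, and contains $\psi$ once. The character $\hat s\lambda$ restricts irreducibly to $E_6(q)_{\rm sc}$, so it has Schur index 1 by (L6) and (S2). A Galois automorphism fixing $\psi$ maps $\hat s\lambda$ to one of its at most two $N_G(\mathbf L)$-conjugates. Thus $\psi$ is small by (S1) and (S3).

Suppose that $\varepsilon=-1$. Then the order of $s$ divides $q+1\equiv2\pmod4$. Choose $\sigma$ that fixes all roots of unity of odd order and sends $i$ to $-i$. It fixes $\hat s$ and $\lambda$, hence $\Psi$. So $\psi^\sigma$ is $\widehat G$-conjugate to $\psi$, and Lemma 2.1 gives $4\nmid m(\psi)$. Thus $\psi$ is small in this case too.

Finally suppose that $\psi$ is not $\widehat G$-invariant. Then $C_{\mathbf G^*}(s)$ is disconnected [Lu2, 5.1], so $s^2=1$. The irreducible character $\operatorname{Ind}_G^{\widehat G}\psi$ equals $\Psi$ on $G$ and vanishes elsewhere. So its values lie in $\mathbb Q(\zeta_3)$. Its index divides 4 by (S2) and (S3), and is not 4 by (S5).

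**Step 3: types $E_8$ and ${}^2F_4$, first cases.** Here $Z(\mathbf G)=1$. By $(**)$ and (S4), it suffices to show that the $p$-part of $m_\ell(\psi)$ divides 2 for each prime $\ell\ge5$ with $\ell\ne p$. Put $K=\mathbb Q_\ell(\psi)$.

Suppose that $C_{\mathbf G^*}(s)$ has type $E_6A_1$, $E_7$, $E_6A_2$ or $E_7A_1$. Unipotent characters of type $A$ are linear combinations of the $R_{\mathbf T}(1)$. So the exceptional factor of the Jordan correspondent of $\psi$ is non-rigid. Every unipotent character of type $A_1$, $A_2$ or ${}^2A_2$ has multiplicity $\pm1$ in some $R_{\mathbf T}(1)$.

Hence, by (L1) and (L5), $\psi$ has multiplicity $\pm1$ in some $R_{\mathbf T}^{\mathbf G}(\theta)$. Either $s$ has order at most 3 or $(*)$ applies, so $[K(\theta):K]\le2$. As before, $m_\ell(\psi)\le2$.

**Step 4: the centralisers of corank two.** Now $C_{\mathbf G^*}(s)$ is dual to a Levi subgroup $\mathbf L$ of type $E_6$ in $E_8$, or of type $B_2$ in $F_4$. We have $\psi=\pm R_{\mathbf L}^{\mathbf G}(\hat s\lambda)$ with $\lambda\ne\bar\lambda$.

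By (L2) and (L5), the character $\psi'=\pm R_{\mathbf L}^{\mathbf G}(\hat s\bar\lambda)$ is the only other irreducible character with the same Deligne–Lusztig multiplicities as $\psi$. So a Galois automorphism fixing $\psi$ also fixes $\psi'$. Therefore
$$\Xi=\psi-\psi'=\pm R_{\mathbf L}^{\mathbf G}\big(\hat s(\lambda-\bar\lambda)\big)$$
is $K$-valued. The reason for passing to $\Xi$ is that its support is restricted.

*Claim. If $\Xi(g)\ne0$ and $x\in\langle g\rangle$ has order $\ell$, then $x$ is $G$-conjugate to an element of $Z(\mathbf L)$.*

By (L4) we may assume that $g_{\rm ss}=h_{\rm ss}$ for some $h\in\mathbf L^F$ with $\lambda(h)\notin\mathbb R$. Suppose that $x\notin Z(\mathbf L)$. Since $\ell$ is good for $\mathbf L$, the group $\mathbf M=C^\circ_{\mathbf L}(x)$ is a proper Levi subgroup of $\mathbf L$ [CE, 13.16]. It contains $C^\circ_{\mathbf L}(h_{\rm ss})$ and has no exceptional component. The function ${}^*R_{\mathbf M}^{\mathbf L}(\lambda)$ is an integer combination of unipotent characters, so it is rational-valued by (L5). Its value at $h$ is $\lambda(h)$ by (L4). This contradiction proves the claim.

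We apply Proposition 3.1 to $2\Xi$, with $r=p$. Let $E=E_C$ satisfy $e_C\Xi|_E\ne0$. We show that $2\Xi|_E\in R_K(E)$.

If $\ell\nmid|C|$, this follows from (S1) and (S4). Otherwise let $x\in C$ have order $\ell$. By the claim we may assume that $x\in Z(\mathbf L)$. If $|E:C_E(x)|\le2$, use Lemma 3.2(a) with $t=1$.

So assume that the cyclic $p$-group $E/C_E(x)$ has order greater than 2. Then $C_{\mathbf G}(x)=\mathbf L$. Indeed, as $\ell\ge5$, a larger centraliser would be a Levi subgroup of corank one. In $E_8$ this contradicts $(*)$. In ${}^2F_4$ there is no $F$-stable one-dimensional torus, since $F^2$ would act on its character group as $\pm$ an odd power of 2.

Thus $E$ normalises $\mathbf L$, and $E/C_E(x)$ embeds in $N_{\mathbf G}(\mathbf L)/\mathbf L$. Choose an $F$-stable maximal torus of $\mathbf L$. Let $\mathbf H$ be generated by $\mathbf L$ and the root subgroups for the roots orthogonal to all roots of $\mathbf L$. This is an $F$-stable subsystem subgroup. It has type $E_6A_2$ in $E_8$, and type $B_2B_2$ in $F_4$, where $p=2$.

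In $E_8$, the group $N_{\mathbf G}(\mathbf L)/\mathbf L$ is dihedral of order 12. So $E/C_E(x)$ is its unique subgroup of order 3, which lies in $N_{\mathbf H}(\mathbf L)/\mathbf L\cong S_3$. In $F_4$ we have $N_{\mathbf G}(\mathbf L)/\mathbf L=N_{\mathbf H}(\mathbf L)/\mathbf L\cong W(B_2)$.

In both cases $E\le\mathbf H^F$. This group is small by hypothesis, so $2\Xi|_E\in R_K(E)$ by (S1).

Proposition 3.1 now gives $2\Xi\in R_K(G)_{(p)}$. Since $\langle2\Xi,\psi\rangle=2$, the $p$-part of $m_\ell(\psi)$ divides 2. ∎

## 6. Proof of Theorem B

Call a finite group $X$ **admissible of dimension $d$** if
$$N=G_1\times\dots\times G_k\ \le\ X\ \le\ \widehat G_1\times\dots\times\widehat G_k\times A.$$
Here $A$ is finite abelian, the groups $G_i\le\widehat G_i$ come from simple simply connected pairs $(\mathbf G_i,F_i)$ as in §5, and $d=\sum\dim\mathbf G_i$.

Every finite reductive group $\mathbf H^F$ is a quotient of an admissible group of dimension at most $\dim[\mathbf H,\mathbf H]$. To see this, lift $F$ along the isogeny $\mathbf H_{\rm sc}\times Z^\circ(\mathbf H)\to\mathbf H$. The preimage of $\mathbf H^F$ is finite and contains $\mathbf H_{\rm sc}^F$. Its first projection consists of elements $g$ with $g^{-1}F(g)$ central.

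Suppose that $F$ permutes $n$ simple factors of $\mathbf H_{\rm sc}$ cyclically, and let $\mathbf G_0$ be one of them, equipped with $F^n$. The map $h\mapsto hF(h)\cdots F^{n-1}(h)$ identifies $G_0$ with the $F$-fixed points of their product. In that product, the elements $g$ with $g^{-1}F(g)$ central form the direct product of the image of $\widehat G_0$ and the centres of the other $n-1$ factors. These centres can be absorbed into $A$.

It therefore suffices to prove that admissible groups are small. We use induction on $d$. If $d=0$, then $X$ is abelian. Otherwise, by induction and the preceding paragraphs, each $\mathbf G_i$ satisfies the hypothesis of Proposition 5.1. Let $\chi\in\operatorname{Irr}X$ lie over $\psi_1\boxtimes\dots\boxtimes\psi_k\in\operatorname{Irr}N$.

**Case 1: no $\psi_i$ is critical.** Choose finite subgroups $Z_i\le Z(\widetilde{\mathbf G}_i)$ such that
$$X\le Y=\prod_i\big(\widetilde{\mathbf G}_i^{F_i}Z_i\big)\times A.$$
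The automorphisms of Lemma 4.1, together with inversion on $A$, define an automorphism $\iota$ of $Y$. It inverts the abelian group $Y/N$. Hence $X$ is $\iota$-stable and normal in $Y$.

Let $\tilde\chi\in\operatorname{Irr}Y$ lie over $\chi$. It is a product of rigid characters of the groups $\widetilde{\mathbf G}_i^{F_i}$ and linear characters of the central subgroups $Z_i$ and $A$. So $\tilde\chi\circ\iota$ is its complex conjugate. By Clifford's theorem, $\chi\circ\iota$ and $\bar\chi$ are $Y$-conjugate. Lemma 2.1 shows that $\chi$ is small.

**Case 2: some $\psi_i$, say $\psi_1$, is critical.** Then $\psi_1$ is small by Proposition 5.1. Put $X'=X/G_1$. Every subgroup of $X'$ containing $N/G_1$ is admissible of smaller dimension, with $A$ replaced by $A\times\widehat G_1/G_1$. So all these subgroups are small.

Suppose first that $\psi_1$ is unipotent, or that the projection of $X$ to $\widehat G_1$ has image $G_1$. Then $\psi_1$ has an extension $\hat\psi_1$ to $X$ with the same field of values. In the unipotent case, pull back from the adjoint group, using (L6).

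By Gallagher's theorem, $\chi=\hat\psi_1\eta$ for a unique $\eta\in\operatorname{Irr}X'$. A Galois automorphism fixing $\chi$ fixes $\psi_1$, hence $\hat\psi_1$ and $\eta$. Over $K=\mathbb Q(\chi)$, fact (S2) gives $[\chi]_K=[\psi_1]_K+[\eta]_K$. So $\chi$ is small.

Otherwise $\psi_1$ is not unipotent and $Z(\mathbf G_1)\ne1$. By the table in §5, $\mathbf G_1$ has type $E_7$, and $X\cong\widehat G_1\times_{C_2}X'$. Proposition 5.1 and the induction hypothesis supply all the assumptions of Lemma 2.2. So $\chi$ is small. ∎

## 7. Proof of Theorem A

We may assume that $\chi$ is faithful, so that $Z=Z(X)$ is cyclic. Put $S=X/Z$. Theorem B covers all quotients of the simply connected groups of Lie type.

Suppose that $X$ has index 2 in a group whose irreducible characters are all real on $X$. Then $\bar\chi$ is conjugate to $\chi$ in that group, and Lemma 2.1 applies. This covers $A_n$ and $2.A_n$, by Schur's description of the characters of $2.S_n$. It also covers $2.\Omega_8^+(2)<W(E_8)$; the three double covers of $\Omega_8^+(2)$ are isomorphic by triality.

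For the sporadic groups and their covers, Feit [Fe] determined the local indices, and they are at most 2. He left open a question about one character of $2.Suz$, so we include that group below.

By the classification and the list of Schur multipliers [At], the remaining groups $S$ are those in the following table. Their prime divisors are at most 19. For $\ell\ge5$ they have no element of order $\ell^2$, and an element $\bar x$ of order $\ell$ has centraliser $\langle\bar x\rangle\times J$. The table gives $J$ for $\ell=5,7$. For $\ell\ge11$ we have $J=1$, except that $J=S_3$ for $\ell=11$ in ${}^2E_6(2)$. These data, and the subgroups used below, can be read from [At].

| $S$ | order of $Z$ divides | $J$ for $\ell=5$ | $J$ for $\ell=7$ |
|---|---|---|---|
| $A_6$ | 6 | 1 | – |
| $A_7$ | 6 | 1 | 1 |
| $L_3(4)$, $U_4(3)$ | 12 | 1 | 1 |
| $Sz(8)$ | 2 | 1 | 1 |
| ${}^2F_4(2)'$ | 1 | $D_{10}$ | – |
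| $G_2(3)$ | 3 | – | 1 |
| $G_2(4)$ | 2 | $A_5$ | $C_3$ |
| $Sp_6(2)$ | 2 | $S_3$ | 1 |
| $U_6(2)$ | 6 | $S_3$ | 1 |
| $\Omega_7(3)$ | 6 | $S_4$ | $C_2$ |
| $F_4(2)$ | 2 | $S_6$ | $L_3(2)$ |
| ${}^2E_6(2)$ | 6 | $A_8$ | $L_3(2)$, $L_3(4)$ |
| $Suz$ | 2 | $A_5$, $A_6$ | $A_4$ |

Suppose that $m(\chi)>2$. By (S4), some $m_\ell(\chi)$ is divisible by a number $k\mid\ell-1$ that is 4 or an odd prime. In particular $\ell\ge5$. Let $r$ be the prime dividing $k$.

We show that every $x\in X$ of order $\ell$ satisfies one of these conditions.

1. $k$ does not divide $|N_X(\langle x\rangle):C_X(x)|$.
2. $C_X(x)$ has no element of order $k$.
3. $N_X(\langle x\rangle)$ has a subgroup $\langle x\rangle\rtimes Y$ of $r'$-index containing $C_X(x)$, and some $t\in Z(Y)$ satisfies $t^{\ell-1}=1$ and $k\nmid|Y:C_Y(x)\langle t\rangle|$.

This gives a contradiction, as follows. If $\ell$ divides $|E_C|$, then $E_C$ has a normal Sylow subgroup $\langle x\rangle$ of order $\ell$. Apply Lemma 3.2 to $E_C$ under condition 1 or 2. Under condition 3, we have $E_C\le\langle x\rangle Y$, and we apply it to $\langle x\rangle\rtimes(E_C\cap Y)\langle t\rangle$. So every $E_C$ lies in a subgroup none of whose $\ell$-adic indices is divisible by $k$. With $K=\mathbb Q_\ell(\chi)$, Proposition 3.1 gives $(k/r)\chi\in R_K(X)_{(r)}$. Hence $k\nmid m_\ell(\chi)$.

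We now check the conditions. Let $\bar x$ be the image of $x$ in $S$, and let $\hat J$ be the preimage of $J$ in $X$. Then $C_X(x)=\langle x\rangle\times\hat J$.

**The pairs $(\ell,k)=(11,5),(13,4),(17,4)$.** Condition 2 holds, since $k\nmid|\hat J|$.

**The pairs $(13,3),(19,3)$.** Condition 2 holds unless $3\mid|Z|$. In that case $S$ is $G_2(3)$, $\Omega_7(3)$ or ${}^2E_6(2)$. Choose a 3-element $t$ that generates the Sylow 3-subgroup of $N_X(\langle x\rangle)/C_X(x)$. The group $Y=Z\langle t\rangle$ is abelian, so condition 3 holds provided that $t^{\ell-1}=1$.

For $\ell=13$, the subgroup $13{:}3$ lies in $L_2(13)<G_2(3)<\Omega_7(3)$, or in $F_4(2)<{}^2E_6(2)$. Both $L_2(13)$ and $F_4(2)$ have multiplier of order 2. So $t$ can be chosen of order 3.

For $\ell=19$, it suffices that $3.{}^2E_6(2)$ has no element of order 27. A maximal torus of type $w\in W(E_6)$ has exponent dividing $(-2)^{o(w)}-1$. This is divisible by 27 only if $o(w)=9$, and then the torus has order 57.

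**The pair $(7,3)$.** Condition 2 holds for $Sz(8)$. In the other groups, $\bar x$ lies in a subgroup $L\cong L_3(2)$, which can be chosen to centralise $J$ when $|J|>2$. For this, use
$$SL_3(4)<G_2(4),\qquad L_3(2)\times L_3(2)<F_4(2)<{}^2E_6(2),$$
$$L_3(2)\times L_3(4)<{}^2E_6(2),\qquad A_4\times L_3(4)<Suz.$$

The derived subgroup of the preimage of $L$ is $L_3(2)$ or $SL_2(7)$. It contains an element $t$ of order 3 that acts nontrivially on $\langle x\rangle$. This element centralises $\hat J$: use the three subgroups lemma if $|J|>2$, and coprime action if $|J|\le2$. So condition 3 holds with $Y=\hat J\langle t\rangle$.

**The pair $(5,4)$.** Condition 1 holds for $A_6$, $L_3(4)$ and $G_2(4)$. Condition 2 holds for $A_7$, $Sz(8)$ and ${}^2F_4(2)'$.

For $U_4(3)$ use $5{:}4<A_7<U_4(3)$. The multiplier of $A_7$ has order 6. So some 2-element $\hat y\in X$ of order at most 8 acts on $\langle x\rangle$ with order 4. Take $Y=Z\langle\hat y\rangle$ and $t=\hat y^2$.

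In the other cases $4\nmid|Z|$ and $Z(J)=1$. Assume that condition 1 fails. Then $N_S(\langle\bar x\rangle)=\langle\bar x\rangle\rtimes\bar Y$, where $\bar Y/J\cong C_4$ and $\bar Y$ embeds in $\operatorname{Aut}(J)\times C_4$. Let $Y$ be the preimage of $\bar Y$. It suffices to find $t\in Z(Y)$ that inverts $x$ and satisfies $t^4=1$.

- Let $J$ be $S_3$, $S_4$ or $S_6$. Then $\bar Y=J\times\langle y\rangle$ with $y$ of order 4. For the first two groups this holds because they are complete; for the third use $S_6\times S_6<F_4(2)$. Lift $y$ to a 2-element $\hat y$. Its commutators with $\hat J$ are central of order at most 2. So $t=\hat y^2$ works.

- Let $J$ be $A_5$ or $A_8$. Its automorphism group is the symmetric group. So $\bar Y=J\rtimes\langle y\rangle$, where $y$ has order 4 and acts on $J$ trivially or as a transposition. Lift $y$ to a 2-element $\hat y$. Since $J$ is perfect, $t=\hat y^2$ centralises $\hat J$, and so it works.

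- Let $J=A_6$ in $Suz$. The subgroup $A_5\times A_6$ gives an involution that inverts $\bar x$ and centralises $J$. After conjugating by a power of $\bar x$, it lies in $\bar Y$, and it is central there. Let $t$ be a lift. The involutions of $J$ lie in class $2A$ and lift to involutions, so $\hat J=Z\times J_0$ with $J_0\cong A_6$. The group $Y/J_0$ is cyclic modulo a central subgroup, hence abelian. Thus $[t,Y]\le Z\cap J_0=1$.

This proves Theorem A. ∎

## References

[AM] P. Arote, M. Mishra, *Prasad's conjecture about dualizing involutions*, arXiv:2211.11395.

[At] J. H. Conway, R. T. Curtis, S. P. Norton, R. A. Parker, R. A. Wilson, *Atlas of Finite Groups*, Oxford, 1985.

[BS] M. Benard, M. Schacher, *The Schur subgroup II*, J. Algebra 22 (1972).

[Ca] R. W. Carter, *Finite Groups of Lie Type*, Wiley, 1985.

[CE] M. Cabanes, M. Enguehard, *Representation Theory of Finite Reductive Groups*, Cambridge, 2004.

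[DM1] F. Digne, J. Michel, *On Lusztig's parametrization of characters of finite groups of Lie type*, Astérisque 181–182 (1990).

[DM2] F. Digne, J. Michel, *Representations of Finite Groups of Lie Type*, first edition, Cambridge, 1991.

[Dr] A. Dress, *A characterisation of solvable groups*, Math. Z. 110 (1969).

[Fe] W. Feit, *The computations of some Schur indices*, Israel J. Math. 46 (1983).

[Ge1] M. Geck, *Character values, Schur indices and character sheaves*, Represent. Theory 7 (2003).

[Ge2] M. Geck, *On the Schur indices of cuspidal unipotent characters*, in *Finite Groups 2003*, de Gruyter, 2004; arXiv:math/0306267.

[GM] M. Geck, G. Malle, *The Character Theory of Finite Groups of Lie Type*, Cambridge, 2020.

[Go1] R. Gow, *Schur indices of some groups of Lie type*, J. Algebra 42 (1976).

[Go2] R. Gow, *On the Schur indices of characters of finite classical groups*, J. London Math. Soc. 24 (1981).

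[La] F. Ladisch, *On Clifford theory with Galois action*, J. Algebra 457 (2016).

[Lu1] G. Lusztig, *Characters of Reductive Groups over a Finite Field*, Princeton, 1984.

[Lu2] G. Lusztig, *On the representations of reductive groups with disconnected centre*, Astérisque 168 (1988).

[Lu3] G. Lusztig, *Rationality properties of unipotent representations*, J. Algebra 258 (2002).

[Oh1] Z. Ohmori, *On the upper bounds of the Schur indices of simple finite groups of Lie type*, Proc. Japan Acad. Ser. A 72 (1996).

[Oh2] J. Ohmori, *On the Schur indices of characters of finite reductive groups in bad characteristic cases*, Osaka J. Math. 40 (2003).

[Pr] D. Prasad, *Generalizing the MVW involution, and the contragredient*, Trans. Amer. Math. Soc. 372 (2019).

[Sh] K. Shinoda, *The conjugacy classes of the finite Ree groups of type $(F_4)$*, J. Fac. Sci. Univ. Tokyo 22 (1975).

[TV] S. Trefethen, C. R. Vinroot, *A computational approach to the Frobenius–Schur indicators of finite exceptional groups*, arXiv:1905.09379.

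[Tu1] A. Turull, *The Schur index of projective characters of symmetric and alternating groups*, Ann. of Math. 135 (1992).

[Tu2] A. Turull, *The Schur indices of the irreducible characters of the special linear groups*, J. Algebra 235 (2001).

[Tu3] A. Turull, *Schur indices of perfect groups*, Proc. Amer. Math. Soc. 130 (2002).

[Ya] T. Yamada, *The Schur Subgroup of the Brauer Group*, Lecture Notes in Math. 397, Springer, 1974.
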